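\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}

\begin{document}

\title{A Flyping Theorem for Highly Twisted Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A link diagram is highly twisted if it is prime and twist reduced, and
each of its twist regions contains many crossings. Such a diagram need
not be alternating. We show that two highly twisted diagrams represent
the same link if and only if they are related by flypes. The number of
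crossings required in each twist region is a universal constant,
independent of the size of the diagram. This classifies highly twisted
links, and shows that their symmetries can be read from a diagram.

The proof recovers the twist regions from short geodesics in the link
complement. It uses cone deformation, with the boundary terms weighted
by distance.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

A link is usually given by a diagram, and the first question one can
ask about two diagrams is whether they give the same link. For a few
classes of diagrams the answer can be seen directly. Schubert
classified 2--bridge links \cite{schubert}, and Bonahon and Siebenmann
classified arborescent links \cite{bs}. The best known result of this
kind is Tait's flyping conjecture, proved by Menasco and
Thistlethwaite: two reduced, prime, alternating diagrams of a link are
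related by flypes \cite{mt}.

Hyperbolic geometry has singled out another large class, the diagrams
with many crossings in every twist region. Any planar arrangement of
twist regions is allowed, subject to mild reduction hypotheses, and
each region may be twisted in either direction. Purcell used cone
deformation to estimate the cusp shape of a knot from such a diagram
\cite{purcell}. Futer and Purcell studied the Dehn surgeries on these
links \cite{fp}, and Lazarovich, Moriah and Pinsky showed that three
crossings per twist region already force hyperbolicity \cite{lmp}.

Those results pass from the diagram to the geometry. In this paper we
go in the other direction, and show that the geometry determines the
diagram. We obtain the analogue of the Menasco--Thistlethwaite theorem
for the whole class.

\subsection{Highly twisted diagrams}

Diagrams are connected, and lie on a projection sphere $S^2\subset S^3$.

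\begin{define}
A \emph{twist region} of a diagram $D$ is a maximal string of bigons
arranged end to end, or a crossing adjacent to no bigon. We require
each twist region to be alternating, so a region with at least two
crossings is a right-handed or left-handed twisted pair of strands.

The diagram is \emph{prime} if each simple closed curve meeting $D$
transversely in two points of edges bounds a disk with no crossings.
It is \emph{twist reduced} if each simple closed curve which meets $D$
only at two crossings, and passes between opposite faces at both,
bounds a string of bigons on one side.

We call $D$ \emph{highly twisted} if it is prime and twist reduced, has
at least two twist regions, and has at least $10^{10}$ crossings in
each twist region.
\end{define}

\begin{define}
Suppose a disk in $S^2$ meets $D$ in a tangle sum $T+Q$, where $T$ is an
entire twist region, drawn as a horizontal row of crossings. Rotate $Q$
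about the horizontal axis, by one half-turn for each crossing of $T$, so
that the twist region moves to the other side of $Q$. We call this move,
and the homeomorphism of $S^3$ which performs it, a \emph{flype}. It is
a composition of classical flypes, one for each crossing of $T$. It is
\emph{trivial} if $Q$, or the part of $D$ outside the disk, has no
crossings.

A \emph{flat homeomorphism} is an orientation preserving homeomorphism
of $S^3$ which preserves $S^2$ and carries one diagram to another. It
may turn $S^2$ over.
\end{define}

\begin{theorem}\label{thm:main}
Let $D$ and $D'$ be highly twisted diagrams of links $K$ and $K'$. Then
$K$ and $K'$ are isotopic if and only if $D$ can be taken to $D'$ by
flypes and a flat homeomorphism.

Moreover, let $f\colon (S^3,K)\to(S^3,K')$ be any orientation preserving
homeomorphism. Then on $S^3-K$, the map $f$ is isotopic to a composition
of nontrivial flypes, at most one for each twist region, followed by a
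flat homeomorphism.
\end{theorem}

\begin{corollary}\label{cor:invariants}
Let $K$ have a highly twisted diagram. For each $c$, the numbers of
right-handed and of left-handed twist regions with exactly $c$ crossings
are the same in all highly twisted diagrams of $K$. If $K$ is oriented,
these diagrams have the same writhe. If $K$ is amphichiral, then for
each $c$ the right-handed and left-handed counts are equal.
\end{corollary}

\begin{corollary}\label{cor:rigid}
Suppose a highly twisted diagram $D$ of $K$ admits only trivial flypes.
Then up to flat homeomorphism, $D$ is the only highly twisted diagram of
$K$, and every symmetry of $K$ preserving the orientation of $S^3$ is
induced by a flat homeomorphism from $D$ to itself.
\end{corollary}

The closest earlier results concern plats. Moriah and Purcell proved
uniqueness for highly twisted plats which are long compared to their
width \cite{mp}, and Lazarovich, Moriah, Pinsky and Purcell removed most
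of the restriction on length \cite{lmpp}. Those theorems compare two
plats, and need only three or four crossings per twist region.
Theorem \ref{thm:main} compares diagrams of any shape, and needs many
more. Hoffman, Millichap and Worden studied the symmetries of knots
whose twisting is large relative to a fixed augmented link \cite{hmw}.
Millichap and Trapp used reflection surfaces to show that flat fully
augmented links are determined by their complements \cite{mtr}, and
thrice-punctured spheres in augmented links were classified by Morgan,
Ransom, Spyropoulos, Trapp and Ziegler \cite{mrstz}. Our last two
sections use ideas of the same kind.

We have not tried to optimize the constant $10^{10}$. Its important
feature is that it does not depend on the diagram. We also make no
claim about crossing number: a nonalternating highly twisted diagram of
a 2--bridge link, for example, is not minimal.

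\subsection{Cone deformations}

Encircle each twist region by an unknot, called a crossing circle. We
would like to recognize the crossing circles as the short geodesics in
$S^3-K$. There are two obstacles.

The first is that the drilling and filling theorems of Hodgson and
Kerckhoff \cite{hk:univ} and of Futer, Purcell and Schleimer \cite{fps}
place their hypothesis on the \emph{total} length of the geodesics
involved. For a diagram, this asks for an amount of twisting that grows
with the number of twist regions. We will use the following statement
instead. Recall that the \emph{normalized length} of a slope on a cusp
torus is its length divided by the square root of the area.

\begin{theorem}\label{thm:cone}
Let $M$ be a complete orientable hyperbolic $3$--manifold of finite
volume.
\begin{enumerate}
\item Fill any number of cusps of $M$, each along a slope of normalized
length at least $10^5$. The result has a complete hyperbolic metric in
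which the cores of the solid tori are geodesics, each of length less
than $2\cdot 10^{-9}$.
\item Let $\Sigma\subset M$ be a geodesic link whose components each
have length less than $2\cdot10^{-9}$, and let $\Sigma_0$ be a sublink.
Then $M-\Sigma_0$ has a complete hyperbolic metric in which the
components of $\Sigma-\Sigma_0$ are geodesics, each of length less than
$4\cdot10^{-9}$.
\end{enumerate}
\end{theorem}

Purcell bounds the change in a cusp by a sum of boundary terms, one for
each component of the singular locus \cite[Section 3]{purcell}. We
weight each term by $e^{-2d}$, where $d$ measures distance to the
component under study. Brock and Bromberg derived exponential decay of
deformations from the same boundary formula \cite{bb}, and
Hamenst\"adt and J\"ackel used exponentially weighted estimates to drill
and fill sparse families of geodesics \cite{hj}. Crossing circles are
not sparse. Proposition \ref{prop:sum} shows that the weighted sum is
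controlled nevertheless.

The second obstacle is that $S^3-K$ may have short geodesics which are
not crossing circles, so length alone does not identify the twist
regions. We separate the two kinds using a reflection. It preserves
the meridian of each extra short geodesic, but not the meridian of any
crossing circle, and it turns out to be independent of the diagram.

\subsection{Organization of this paper}

Section \ref{sec:background} recalls what we need about cone
deformations. In Section \ref{sec:tubes} we bound the weighted sum of
the areas of tubes. In Section \ref{sec:boundary} we apply this to the
boundary terms and prove Theorem \ref{thm:cone}. In Section
\ref{sec:reflect} we show that the crossing circles depend only on the
link. In Section \ref{sec:diagrams} we recover the diagram, and prove
Theorem \ref{thm:main} and its corollaries.

\section{Background on Cone Deformation}\label{sec:background}

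\subsection{Cone structures}

Let $N$ be a compact orientable 3--manifold whose boundary is a union of
tori, with a slope $s_j$ chosen on the $j$-th torus.

\begin{define}
A \emph{cone structure} on $N$ with angles $\alpha_j\in[0,2\pi]$ is a
finite volume hyperbolic metric on the interior of $N$ of the following
form. If $\alpha_j=0$, the $j$-th end is a cusp. If $\alpha_j>0$, the
completion fills this end along $s_j$, and the core $\Sigma_j$ is a
closed geodesic with cone angle $\alpha_j$. We write $M$ for the
completion and $\ell_j$ for the length of $\Sigma_j$. We count
$\Sigma_j$ as part of the singular locus even when $\alpha_j=2\pi$.
\end{define}

A \emph{tube} is a closed $R$--neighborhood of some $\Sigma_j$, or a
closed horoball neighborhood of a cusp. In the second case we set
$R=\infty$. Define $\eps_j=\ell_j/\alpha_j$ if $\alpha_j>0$, and
$\eps_j=L_j^{-2}$ if $\alpha_j=0$, where $L_j$ is the normalized length
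of $s_j$. Then $\eps_j$ is continuous along a deformation, including at
angle zero \cite[equation (37)]{hk:univ}.

The boundary of a tube is a Euclidean torus. If $s_j$ has length $m$ on
this torus, then
\begin{equation}\label{eq:area}
\area=\eps_j\,m^2\coth R,
\qquad\text{and}\qquad m=\alpha_j\sinh R\ \text{ when }\alpha_j>0.
\end{equation}
Increasing the radius by $s$ multiplies the area by
$\sinh(2R+2s)/\sinh(2R)$, or by $e^{2s}$ at a cusp. When $R\geq1.2$,
\begin{equation}\label{eq:growth}
\text{this factor lies between } e^{2s} \text{ and } 1.01\,e^{2s}.
\end{equation}

We use three standard results.

\begin{enumerate}
\item[(D1)] Cone structures with angles at most $2\pi$ are locally
parameterized by their angles \cite{hk:rigid}. Near a complete
structure with all angles zero, this is Thurston's hyperbolic Dehn
surgery theorem.
\item[(D2)] Let $M_t$, $t<t_\infty$, be a smooth path of cone structures
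whose angles converge as $t\to t_\infty$. If the volumes are bounded
above and the radius of an embedded tube about the singular locus is
bounded below, then the path extends continuously to $t_\infty$. This
is \cite[Theorem 3.12]{hk:univ}; for links and manifolds with cusps,
see the proof of \cite[Theorem 5.1]{fps}.
\item[(D3)] In a complete orientable hyperbolic 3--manifold, the closed
geodesics of length less than $10^{-8}$ are simple, and their tubes of
radius $2$ are embedded and pairwise disjoint. This is a weak form of
Meyerhoff's tube theorem \cite{meyerhoff}.
\end{enumerate}

\subsection{Boundary terms}

Let $M_t$ be a smooth path of cone structures, and fix a time at which
each angle is either positive or locally constant. The following is
from \cite[Section 2]{hk:univ}. For several singular components and
cusps, see \cite[Sections 2 and 3]{purcell} and \cite[Section 5]{fps}.

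The infinitesimal deformation has a harmonic representative
$\omega=\eta+i*D\eta$, where $\eta$ is a 1--form with values in the
tangent bundle. The boundary formula \cite[Lemma 2.3]{hk:univ} says
that the vector field $J$ dual to the 2--form $\eta\wedge *D\eta$, with
the appropriate sign, satisfies $\Div J=|\eta|^2+|D\eta|^2$. By the
Cauchy--Schwarz inequality,
\begin{equation}\label{eq:pointwise}
|J|\leq|\eta|\,|D\eta|\leq\tfrac12\Div J.
\end{equation}

In an embedded tube $U$ about the $j$-th end, $\omega$ is the sum of a
standard form $u_j\,\omega_m+(x_j+iy_j)\,\omega_\ell$ and a correction
term which does not change the holonomy of $\partial U$. The real
numbers $u_j$ and $x_j$ satisfy
\begin{equation}\label{eq:rates}
u_j=-\frac1{4\alpha_j^2}\,\frac{d(\alpha_j^2)}{dt},
\qquad
\frac{d}{dt}\log\eps_j=2x_j,
\end{equation}
and $u_j=0$ at a cusp. The \emph{boundary term} $b(U)$ is the flux of
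$J$ into $U$. It is at most the corresponding flux for the standard form
\cite[Lemmas 2.5 and 2.6]{hk:univ}, which is computed on page 382 of
\cite{hk:univ}. With $\mathrm{sh}=\sinh R$ and $\mathrm{ch}=\cosh R$,
the result is
\begin{equation}\label{eq:b}
\frac{b(U)}{\area(\partial U)}\leq
-\frac{\mathrm{sh}}{\mathrm{ch}}\Bigl(2+\frac1{\mathrm{ch}^2}\Bigr)(x_j^2+y_j^2)
-\frac{2u_jx_j}{\mathrm{sh}\,\mathrm{ch}^3}
+\frac{\mathrm{sh}^2+\mathrm{ch}^2}{\mathrm{sh}^3\,\mathrm{ch}^3}\,u_j^2.
\end{equation}
At a cusp the right side is $-2(x_j^2+y_j^2)$
\cite[Lemma 3.1]{purcell}.

\section{Bounding the tubes}\label{sec:tubes}

\begin{define}
A cone structure is \emph{admissible} if $\eps_j<10^{-9}$ for all $j$,
and the tubes of radius $2$ about the singular components are embedded
and pairwise disjoint.
\end{define}

Throughout this section $M$ is admissible. We will place two nested
tubes about each end.

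\subsection{Outer and inner tubes}

The first lemma is a crude version of the packing estimate in
\cite[Section 4]{hk:univ}.

\begin{lemma}\label{lem:outer}
The tubes $V_j$ with $\area(\partial V_j)=1/20$ are embedded and
pairwise disjoint. Each has radius greater than $3$.
\end{lemma}

\begin{proof}
If $\alpha_j>0$, the radius of $V_j$ satisfies
$\sinh R\cosh R=1/(20\,\eps_j\alpha_j^2)>10^6$, so $R>3$. Start with the
tubes of radius $2$ and with very small cusp neighborhoods, and expand
them one at a time. It suffices to show that if a tube $V$ becomes
tangent to itself or to another tube, then $\area(\partial V)>1/20$.

In the universal cover of the interior of $N$, a lift $\widetilde V$ of
$V$ then touches a different lift $\widetilde V'$ of some tube at a
point $p$. Distinct lifts still have disjoint interiors. The point $p$
is at distance at least $2$ from the singular locus, so the ball of
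radius $2$ about $p$ is a standard hyperbolic ball. Let
$q\in\widetilde V'$ lie at distance $1/2$ from $p$ along the common
normal.

Suppose a nontrivial element $g\in\pi_1(\partial V)$ translates
$\partial\widetilde V$ by at most $1/4$. Moving outward from $V$ by
$1/2$ stretches lengths by a factor less than $2$, so $\dist(q,gq)<1/2$.
Hence $gq$ is interior to both $\widetilde V'$ and $g\widetilde V'$, and
these lifts coincide. Now $\widetilde V$ and $\widetilde V'$ touch at
the two nearby points $p$ and $gp$. This is impossible, since they are
strictly convex and have disjoint interiors.

So every closed geodesic of $\partial V$ is longer than $1/4$, and
$\area(\partial V)>\frac{\sqrt3}{2}\cdot\frac1{16}>\frac1{20}$.
\end{proof}

Let $U_j$ be the tube on whose boundary $s_j$ has length $10$, and put
$a_j=\area(\partial U_j)$. Its radius satisfies $\sinh R\geq10/(2\pi)$,
so $R>1.2$ and $\coth R<1.2$. By \eqref{eq:area},
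\begin{equation}\label{eq:aj}
a_j\leq120\,\eps_j.
\end{equation}
In particular $U_j\subset V_j$. Let $H_j$ be the distance from
$\partial U_j$ to $\partial V_j$. By \eqref{eq:growth},
\begin{equation}\label{eq:Hj}
e^{-2H_j}\leq21\,a_j.
\end{equation}

\subsection{The weighted sum}

The number of tubes within distance $d$ of a given one may grow like
$e^{2d}$, so counting them is not enough to bound the sum below.
Instead we follow the geodesics which leave one tube, and show that
each other tube stops a definite share of them from minimizing.

\begin{prop}\label{prop:sum}
For each $j$,
$$\sum_{k\neq j}a_k\,e^{-2\dist(U_j,U_k)}\leq\frac{a_j}2.$$
\end{prop}

\begin{proof}
Write $d(y)=\dist(y,V_j)$ and $d_k=\dist(V_j,V_k)$. Let $A(s)$ be the
area of the torus parallel to $\partial V_j$ at distance $s$ outside it,
computed from \eqref{eq:area} whether or not that torus is embedded. On
$M-V_j$ define
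$$G(y)=\int_{d(y)}^\infty\frac{ds}{A(s)}.$$
Since $A(0)=1/20$, equation \eqref{eq:growth} gives
\begin{equation}\label{eq:G}
9\,e^{-2d}\leq G\leq10\,e^{-2d}.
\end{equation}

For $p\in\partial V_j$, let $\gamma_p(s)$ be the outward normal
geodesic, followed for as long as it minimizes distance to $V_j$. A
minimizing path cannot cross a singular geodesic of angle less than
$2\pi$. Also $d$ is Lipschitz, hence differentiable almost everywhere.
So almost every point of $M-V_j$ lies on exactly one segment $\gamma_p$.
In the coordinates $(p,s)$ the volume form is $A(s)\,ds\,d\nu(p)$, where
$\nu$ is area on $\partial V_j$ normalized to have total mass $1$, and
$\nabla G=-\gamma_p'(s)/A(s)$. Therefore, for any Lipschitz function
$\psi\colon M\to[0,1]$ whose gradient has compact support,
\begin{equation}\label{eq:flux}
-\int_{M-V_j}\langle\nabla G,\nabla\psi\rangle
=\int_{\partial V_j}\Bigl(\int\frac{d}{ds}\psi(\gamma_p(s))\,ds\Bigr)d\nu(p)
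\leq1.
\end{equation}

We choose $\psi$ as follows. It is $0$ outside $\bigcup_{k\neq j}V_k$,
and $1$ on each $U_k$ with $k\neq j$. In the shell $V_k-U_k$, let
$h\in[0,H_k]$ be the depth below $\partial V_k$, and let $A_k(h)$ be the
area of the torus at depth $h$. There we take $\psi$ to be the function
of $h$ with
$$\frac{d\psi}{dh}=\frac{\kappa_k}{A_k(h)},\qquad
\frac1{\kappa_k}=\int_0^{H_k}\frac{dh}{A_k(h)}.$$
By \eqref{eq:growth}, $A_k(h)\geq a_ke^{2(H_k-h)}$, so
$\kappa_k\geq2a_k$. Let $F_k(h)$ be the mean value of $G$ on the torus
at depth $h$. The radial flow preserves normalized area, so this shell
contributes
$$-\kappa_k\int_0^{H_k}F_k'(h)\,dh=\kappa_k\bigl(F_k(0)-F_k(H_k)\bigr)$$
to the left side of \eqref{eq:flux}. We estimate the two mean values.

On $\partial U_k$ we have $d\geq d_k+H_k$. By \eqref{eq:G},
\eqref{eq:Hj} and \eqref{eq:aj}, and since $\eps_k<10^{-9}$,
$$F_k(H_k)\leq10\cdot21\cdot120\,\eps_k\,e^{-2d_k}
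\leq\sqrt{\eps_k}\,e^{-2d_k}.$$

Let $m$ be the length of $s_k$ on $\partial V_k$. Then $m\geq10$, and
$1/m\geq\sqrt{20\,\eps_k}$ by \eqref{eq:area}. Cutting $\partial V_k$
along $s_k$ gives an annulus of circumference $m$ and height $1/(20m)$.
Take a rectangle in this annulus of width $1$ and full height,
containing a point where $d=d_k$ at its center. It makes up a fraction
$1/m$ of the area, and $d\leq d_k+1$ on it. Hence
$$F_k(0)\geq9e^{-2}\sqrt{20\,\eps_k}\;e^{-2d_k}
\geq5\sqrt{\eps_k}\,e^{-2d_k}.$$
Substituting into \eqref{eq:flux}, we obtain
\begin{equation}\label{eq:absorb}
\sum_{k\neq j}a_k\sqrt{\eps_k}\,e^{-2d_k}\leq\frac18.
\end{equation}

Finally, $\dist(U_j,U_k)\geq H_j+d_k+H_k$. Using \eqref{eq:Hj},
\eqref{eq:aj} and \eqref{eq:absorb} in turn,
$$\sum_{k\neq j}a_ke^{-2\dist(U_j,U_k)}
\leq441\,a_j\sum_{k\neq j}a_k^2e^{-2d_k}
\leq\frac{441\cdot120\cdot10^{-9/2}}{8}\,a_j<\frac{a_j}{2}.\qedhere$$
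\end{proof}

\section{Bounding the boundary terms}\label{sec:boundary}

We now consider a smooth path of admissible cone structures, at a time
when each angle is positive or locally constant, and assume
\begin{equation}\label{eq:speed}
\Bigl|\frac{d(\alpha_k^2)}{dt}\Bigr|\leq(2\pi)^2\quad\text{for all }k.
\end{equation}

\begin{lemma}\label{lem:b}
For each $k$, we have $b(U_k)\leq a_k\bigl(\frac1{40}-x_k^2\bigr)$.
\end{lemma}

\begin{proof}
At a cusp this is immediate. Otherwise let $R>1.2$ be the radius of
$U_k$, and put $\sigma=|u_k|/\sinh^2R$. Since $\alpha_k\sinh R=10$,
equations \eqref{eq:rates} and \eqref{eq:speed} give
$\sigma\leq\pi^2/100<1/10$. The three terms on the right of
\eqref{eq:b} are at most $-\frac32x_k^2$, $\sigma|x_k|$ and $2\sigma^2$
respectively. As $\sigma|x_k|\leq\frac12(x_k^2+\sigma^2)$, their sum is
at most $-x_k^2+\frac52\sigma^2$.
\end{proof}

\begin{lemma}\label{lem:rate}
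For each $j$, we have $\bigl|\frac d{dt}\log\eps_j\bigr|\leq\frac12$.
\end{lemma}

\begin{proof}
Fix $j$. A \emph{chain} is a sequence of indices $j=k_0,k_1,\dots,k_p$
with $p\geq0$ and consecutive terms distinct. Its \emph{weight} is
$\prod_{i=1}^pe^{-2\dist(U_{k_{i-1}},U_{k_i})}$. Let $\phi_k$ be the
largest weight of a chain ending at $k$, so $\phi_j=1$. By Proposition
\ref{prop:sum} and induction on $p$, the sum over chains of length $p$
of the weight times $a_{k_p}$ is at most $2^{-p}a_j$. Hence
\begin{equation}\label{eq:chains}
\sum_k\phi_k\,a_k\leq2a_j.
\end{equation}

Let $W$ be the compact manifold obtained by removing the interiors of
the $U_k$, and define
$$\phi(y)=\max_k\ \phi_k\,e^{-2\dist(y,U_k)},\qquad y\in W.$$
This function is Lipschitz, with $|\nabla\phi|\leq2\phi$ almost
everywhere. Since $\phi_k\geq\phi_l\,e^{-2\dist(U_l,U_k)}$ for all $k$
and $l$, it has the constant value $\phi_k$ on $\partial U_k$. By the
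divergence theorem and \eqref{eq:pointwise},
$$\sum_k\phi_k\,b(U_k)
=\int_W\bigl(\phi\Div J+\langle\nabla\phi,J\rangle\bigr)\geq0.$$
Lemma \ref{lem:b} and \eqref{eq:chains} now give
$$a_jx_j^2\leq\sum_k\phi_ka_kx_k^2\leq\frac1{40}\sum_k\phi_ka_k
\leq\frac{a_j}{20}.$$
So $|x_j|<1/4$, and the lemma follows from \eqref{eq:rates}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
In case (1), regard $M$ as a cone structure with all angles zero. In
case (2), regard it as a cone structure with angle $2\pi$ along
$\Sigma$. On each cusp which has no slope yet, choose any slope of
normalized length at least $10^5$. In both cases $\eps_j<4\cdot10^{-10}$
for all $j$, and the structure is admissible by (D3).

We try to deform it for $t\in[0,1]$. In case (1), the cusps to be filled
get angle $2\pi\sqrt t$. In case (2), the components of $\Sigma_0$ get
angle $2\pi\sqrt{1-t}$. All other angles stay fixed, so
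\eqref{eq:speed} holds.

Admissibility is an open condition. By (D1), an admissible deformation
exists on a maximal interval $[0,t_\infty)$ with $0<t_\infty\leq1$. On
this interval Lemma \ref{lem:rate} gives
\begin{equation}\label{eq:double}
\eps_j(t)\leq e^{1/2}\eps_j(0)<7\cdot10^{-10},
\end{equation}
and by Lemma \ref{lem:outer} the tubes of radius $3$ are embedded and
disjoint. The lengths $\ell_j$ are bounded, so the volume is bounded, by
the Schl\"afli formula $d\,\mathrm{Vol}=-\frac12\sum\ell_j\,d\alpha_j$.
By (D2) the path extends to $t_\infty$, and the limit is admissible. If
$t_\infty<1$, then (D1) extends it further, a contradiction.

So the deformation reaches $t=1$. There each angle is $0$ or $2\pi$, and
we have the required complete metric. The length bounds follow from
\eqref{eq:double}, since $\ell_j=2\pi\eps_j$ at angle $2\pi$.
\end{proof}

\section{Reflections of augmented links}\label{sec:reflect}

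From now on we use Mostow--Prasad rigidity together with Waldhausen's
theorem \cite{waldhausen}: a homeomorphism between cusped hyperbolic
3--manifolds of finite volume is isotopic to a unique isometry, and
homotopic homeomorphisms are isotopic.

\subsection{The geometry of the augmented link}

Let $D$ be a highly twisted diagram of $K$, with $c_i$ crossings in the
$i$-th twist region. Encircle the two strands of this region by a
\emph{crossing circle} $C_i$. It bounds a disk perpendicular to $S^2$
which meets $K$ twice. Put
$$C=\bigcup C_i,\qquad M=S^3-K,\qquad Y=M-C.$$
In $Y$ the disk becomes a thrice-punctured sphere $P_i$, the
\emph{crossing disk}.

Replace each twist region of $D$ by a single \emph{marked} edge running
along its axis. This gives a trivalent graph $\Lambda\subset S^2$. We
can recover $D$ from $\Lambda$, the numbers $c_i$, and the handedness of
each twist region.

Remove from $Y$ a product neighborhood of each $P_i$ containing the
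crossings of its twist region. The sphere $S^2$ cuts what remains into
two balls. Collapsing the product neighborhoods gives the decomposition
of Agol and Thurston \cite[Appendix]{lackenby}, whose geometry is as
follows. See \cite[Theorem 6.1 and Proposition 6.5]{purcell}, and
\cite[Section 2]{fp} for links.

\begin{theorem}\label{thm:polyhedra}
The manifold $Y$ is hyperbolic. It is the union of two right-angled
ideal polyhedra $B^+$ and $B^-$, which are mirror images of each other.
\begin{enumerate}
\item Each polyhedron has a white face for each face of $\Lambda$, a
shaded triangle for each vertex, and an ideal vertex for each edge. The
$i$-th marked edge gives a vertex on the cusp $C_i$, and unmarked edges
give vertices on $K$.
\item Each white face is glued to its mirror image. The shaded triangles
at the ends of the $i$-th marked edge are glued in pairs to form $P_i$,
which is totally geodesic. This gluing is symmetric under the exchange
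of $B^+$ and $B^-$.
\item Each cusp torus is tiled by rectangles, with two sides in a
\emph{white direction} and two in a perpendicular \emph{shaded
direction}. The punctures of the $P_i$, and in particular the meridians
of $K$, run in the shaded direction.
\item The meridian of $C_i$ is $\mathbf w\pm c_i\mathbf s$, where
$\mathbf w$ and $\mathbf s$ are the white and shaded sides of a
rectangle, and the sign is determined by the handedness of the twist
region. It has normalized length at least $\sqrt{c_i}$.
\end{enumerate}
\end{theorem}

Exchanging $B^+$ and $B^-$ defines an orientation reversing isometric
involution $r$ of $Y$, whose fixed set is the union of the white faces.
On each cusp torus, $r$ is a reflection with mirrors in the white
direction. Thus:

\begin{enumerate}
\item[(R1)] $r$ preserves each cusp. On each cusp torus of $K$ it has
fixed points and reverses the meridian.
\item[(R2)] $r$ does not preserve the meridian slope of any $C_i$, since
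it sends $\mathbf w\pm c_i\mathbf s$ to $\mathbf w\mp c_i\mathbf s$.
\item[(R3)] The fixed set of $r$ cuts each $P_i$ into two ideal
triangles, which $r$ exchanges.
\end{enumerate}

\begin{lemma}\label{lem:short}
Let $\gamma$ be a closed geodesic in $Y$ of length less than $10^{-8}$.
Then $\gamma$ is disjoint from every $P_i$, and $r(\gamma)=\gamma$.
\end{lemma}

\begin{proof}
Every point of a thrice-punctured sphere lies on a horocyclic loop about
a puncture of length at most $4/\sqrt3$. If $\gamma$ met $P_i$, such a
loop would lie in the tube of radius $2$ about $\gamma$. This tube is
embedded by (D3), so it carries no parabolic element. Hence $\gamma$
misses the shaded faces.

A convex polyhedron contains no closed geodesic, so $\gamma$ meets a
white face. Then $\gamma$ meets $r(\gamma)$, and the two are equal by
(D3).
\end{proof}

\subsection{Uniqueness of the reflection}

\begin{lemma}\label{lem:unique}
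Let $X$ be an orientable hyperbolic $3$--manifold of finite volume,
containing a properly embedded, $\pi_1$--injective thrice-punctured
sphere $P$. Let $\mu$ be one puncture of $P$, on a cusp torus $T$, and
suppose the other two punctures lie in two different cusps.

Then up to homotopy, there is at most one orientation reversing
involution of $X$ which preserves every cusp, and which restricts to a
map of $T$ that has a fixed point and reverses $\mu$.
\end{lemma}

\begin{proof}
Write $X=\HH^3/\Gamma$. The three punctures are parabolic, so after
conjugation $\pi_1(P)$ is the level two congruence subgroup $\Gamma(2)$,
with $\mu$ acting by $z\mapsto z+2$ \cite{adams}. Let $\Pi$ be the plane
over $\RR$. The stabilizer of $\Pi$ in $\Gamma$ acts freely on $\Pi$,
and the quotient is a hyperbolic surface covered by $\Pi/\Gamma(2)$. The
latter has Euler characteristic $-1$, so the stabilizer is exactly
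$\Gamma(2)$.

Take an involution as in the statement. Using a fixed point on $T$ as
base point, it induces an involution of $\Gamma$ which preserves the
stabilizer of $\infty$ and inverts $\mu$. By rigidity, this is
conjugation by an orientation reversing isometry of order two which
fixes $\infty$ and inverts $z\mapsto z+2$. Such an isometry has the form
$$z\mapsto-\bar z+v,\qquad v\in\RR.$$

Given two such involutions, the product of the two isometries is a real
translation $\tau$. It normalizes $\Gamma$ and preserves $\Pi$, so it
normalizes $\Gamma(2)$. Hence $\tau(z)=z+n$ for an integer $n$. If $n$
were odd, $\tau$ would exchange the $\Gamma(2)$--orbits of $0$ and $1$,
which correspond to the other two punctures of $P$. These lie in
different cusps of $X$, while both involutions preserve every cusp. So
$n$ is even and $\tau\in\Gamma$. The two involutions are therefore
homotopic to the same isometry of $X$.
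\end{proof}

\subsection{Uniqueness of the crossing circles}

Let $D'$ be a second highly twisted diagram. We use primes for the
objects associated to it.

\begin{prop}\label{prop:circles}
Any homeomorphism $M\to M'$ taking meridians of $K$ to meridians of $K'$
is isotopic to one which takes $C$ onto $C'$.
\end{prop}

\begin{proof}
The manifold $M$ is obtained from $Y$ by filling the meridians of the
$C_i$, which have normalized length at least $10^5$. By Theorem
\ref{thm:cone}(1), $M$ has a hyperbolic metric in which each $C_i$ is a
geodesic of length less than $2\cdot10^{-9}$. The same holds for $M'$.
Isotope the homeomorphism to an isometry, and use it to identify $M$
with $M'$. We show that $C=C'$.

By (D3), the union $\Sigma=C\cup C'$ is a geodesic link. Let
$X=M-\Sigma$. It is hyperbolic, by Theorem \ref{thm:cone}(2) with
$\Sigma_0=\Sigma$.

Apply Theorem \ref{thm:cone}(2) again, with $\Sigma_0=C$. We obtain a
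complete hyperbolic metric on $Y$ in which the components of $\Sigma-C$
are geodesics of length less than $10^{-8}$. After an isotopy, $r$ is an
isometry of this metric and the $P_i$ are totally geodesic. By Lemma
\ref{lem:short}, $P_1$ lies in $X$, and $r$ preserves each component of
$\Sigma-C$. So $r$ restricts to an involution of $X$ preserving every
cusp. Because it extends over $\Sigma-C$, it preserves the meridian
slope of each component of $\Sigma-C$. In the same way, $r'$ restricts
to an involution of $X$ which preserves every cusp, and the meridian
slope of each component of $\Sigma-C'$.

The surface $P_1$ is $\pi_1$--injective in $Y$, hence in $X$. One of its
punctures is a meridian $\mu$ of $K$. Of the other two, one lies on $K$
and one on $C_1$. By (R1), both $r$ and $r'$ satisfy the hypotheses of
Lemma \ref{lem:unique}. So they are homotopic on $X$, and act in the
same way on slopes.

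Suppose $\gamma$ is a component of $C'$ which is not in $C$. Then $r$
preserves its meridian slope, while $r'$ does not, by (R2). This is a
contradiction. Thus $C'\subset C$, and by symmetry $C\subset C'$.
\end{proof}

\section{Diagrams of highly twisted links}\label{sec:diagrams}

Suppose we are given an orientation preserving homeomorphism $M\to M'$
which preserves meridians and takes $C$ onto $C'$. Identify $Y$ with
$Y'$ by the corresponding isometry, and number the twist regions so that
$C_i=C_i'$. Lemma \ref{lem:unique}, applied to $Y$, shows that $r=r'$.
The two polyhedral decompositions can now differ only in their crossing
disks. We show that such a difference is a flype.

\subsection{Crossing disks and flypes}

\begin{lemma}\label{lem:flype}
Suppose $P_i'\neq P_i$. Then there is a nontrivial flype of the $i$-th
twist region of $D$, giving a highly twisted diagram $D_1$, which takes
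$C$ to the crossing circles of $D_1$. Up to isotopy, it takes $P_i'$ and
the $P_j$, $j\neq i$, to the crossing disks of $D_1$.
\end{lemma}

\begin{proof}
Since $r=r'$, the shaded direction on each cusp is the same for $D$ and
$D'$. So $P_i'$ and $P_j$ are parallel in any cusp which they share.
These surfaces are distinct for every $j$, because $P_i$ is the only
crossing disk of $D$ meeting the cusp $C_i$. Their intersection is
therefore a properly embedded union of geodesics in $P_j$. None of these
can run into a cusp, and a thrice-punctured sphere has no simple closed
geodesic. Thus $P_i'$ is disjoint from all the shaded faces of $B^\pm$.

By (R3) for $D'$, the surface $P_i'$ is the union of an ideal triangle
$\Delta\subset B^+$ and its mirror image in $B^-$. The sides of $\Delta$
lie in white faces. Its vertices are ideal vertices of $B^+$, one on
$C_i$ and two on $K$. At each vertex, $\Delta$ passes from one of the
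two white faces there to the other. So $\partial\Delta$ gives a simple
closed curve $\delta\subset S^2$ which crosses $\Lambda$ in the $i$-th
marked edge and in two unmarked edges.

Each side of $\delta$ contains another marked edge. Otherwise $\delta$
would encircle a single vertex of $\Lambda$. Then $\Delta$ would have
the same ideal vertices as a shaded face, and would be equal to it.

Return to the diagram, and slide $P_i$ and $\delta$ to one end of the
$i$-th twist region $T$, so that $\delta$ crosses the two strands along
$P_i$. Let $Q$ be the tangle on the side of $\delta$ away from $T$. Then
$D$ contains the sum $T+Q$, and there are crossings both in $Q$ and
outside $T+Q$.

Enclose $Q$ in a ball whose boundary meets $S^2$ in $\delta$, contains
$P_i$, and misses the other crossing disks. The circle $C_i$ divides the
boundary of the ball into $P_i$ and a second twice-punctured disk $E$.
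This disk meets each polyhedron in a disk bounded by $\delta$, as does
$P_i'$. So $E$ is isotopic to $P_i'$.

Regard the ball as round, with $C_i$ as its equator. The flype rotates
it through $c_i$ half-turns about the axis joining its poles. This
preserves $C_i$ and both hemispheres, and moves the crossings of $T$
from just outside $P_i$ to just outside $E$. Hence $E$ is the crossing
disk of the new twist region. Every other crossing disk is either left
alone or turned with $Q$, and remains a crossing disk.

It remains to check that $D_1$ is highly twisted. A classical flype
changes the checkerboard graph by a Whitney flip. So it preserves
2--connectivity, which is equivalent to primeness. It also preserves the
classes of edges which are in series or in parallel, and a prime diagram
is twist reduced exactly when each such class is a single twist region.
Our flype keeps each twist region intact. So $D_1$ is prime and twist
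reduced, with the same numbers $c_j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Flypes and flat homeomorphisms preserve the isotopy class of a link. So
it suffices to prove the second statement, which we recall.

\medskip
\noindent\textbf{Theorem \ref{thm:main}.}
\emph{Let $D$ and $D'$ be highly twisted diagrams of $K$ and $K'$, and
let $f\colon(S^3,K)\to(S^3,K')$ be an orientation preserving
homeomorphism. Then on $S^3-K$, the map $f$ is isotopic to a composition
of nontrivial flypes, at most one for each twist region, followed by a
flat homeomorphism.}

\begin{proof}
By Proposition \ref{prop:circles}, we may isotope $f$ on $M$ so that it
takes $C$ onto $C'$. Identify $Y$ with $Y'$ as above.

If $P_i'\neq P_i$ for some $i$, perform the flype of Lemma
\ref{lem:flype}, and replace $D$ by $D_1$. We are again in the situation
described at the start of this section. Now the $i$-th crossing disks
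agree, and the others are unchanged. After at most one flype for each
twist region, $P_i=P_i'$ for all $i$.

At this point the shaded faces of the two decompositions agree. So do
the white faces, since $r=r'$. Hence the isometry $Y\to Y'$ takes
polyhedra to polyhedra. After turning the sphere of $D'$ over if
necessary, it takes $B^+$ to ${B'}^+$. It preserves orientation, the
colors of faces, and the set of vertices on crossing circles. By Theorem
\ref{thm:polyhedra}(1), it is described by an orientation preserving
homeomorphism of $S^2$ taking $\Lambda$ to $\Lambda'$, and marked edges
to marked edges.

The isometry also takes the meridian of $C_i$ to the meridian of $C_i'$.
By Theorem \ref{thm:polyhedra}(4), corresponding twist regions have the
same number of crossings and the same handedness. So the homeomorphism
of $S^2$ extends to a flat homeomorphism $g$ taking $D$ to $D'$, and $C$
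to $C'$.

The polyhedral decomposition is constructed from the diagram, so after
an isotopy $g$ preserves it. Then $g$ takes each polyhedron, face and
ideal vertex to the same place as the isometry does. Thus $f$ and $g$
are homotopic on $Y$. They induce the same outer isomorphism on the
quotient group $\pi_1(M)$, so they are homotopic on $M$, and hence
isotopic there.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:invariants}]
Flypes and flat homeomorphisms preserve the size and handedness of each
twist region, and the sign of each crossing of an oriented diagram. The
second statement of Theorem \ref{thm:main} shows that the moves can be
chosen to respect orientations of the links. This gives the first two
claims. For the last, apply the first to a highly twisted diagram and
its mirror image, in which every handedness is reversed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
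The flypes in Theorem \ref{thm:main} are nontrivial, so none can occur.
Take $D'$ to be any highly twisted diagram of $K$ for the first claim,
and $D'=D$ for the second.
\end{proof}

\begin{thebibliography}{99}

\bibitem{adams}
C.~Adams, \emph{Thrice-punctured spheres in hyperbolic 3-manifolds},
Trans. Amer. Math. Soc. \textbf{287} (1985), 645--656.

\bibitem{bs}
F.~Bonahon and L.~Siebenmann, \emph{New geometric splittings of
classical knots and the classification and symmetries of arborescent
knots}, manuscript, 2010.

\bibitem{bb}
J.~Brock and K.~Bromberg, \emph{Geometric inflexibility and 3-manifolds
that fiber over the circle}, J. Topol. \textbf{4} (2011), 1--38.

\bibitem{fp}
D.~Futer and J.~Purcell, \emph{Links with no exceptional surgeries},
Comment. Math. Helv. \textbf{82} (2007), 629--664.

\bibitem{fps}
D.~Futer, J.~Purcell, and S.~Schleimer, \emph{Effective bilipschitz
bounds on drilling and filling}, Geom. Topol. \textbf{26} (2022),
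1077--1188.

\bibitem{hj}
U.~Hamenst\"adt and F.~J\"ackel, \emph{Stability of Einstein metrics and
effective hyperbolization in large Hempel distance}, preprint, 2022.

\bibitem{hk:rigid}
C.~Hodgson and S.~Kerckhoff, \emph{Rigidity of hyperbolic cone-manifolds
and hyperbolic Dehn surgery}, J. Differential Geom. \textbf{48} (1998),
1--59.

\bibitem{hk:univ}
C.~Hodgson and S.~Kerckhoff, \emph{Universal bounds for hyperbolic Dehn
surgery}, Ann. of Math. (2) \textbf{162} (2005), 367--421.

\bibitem{hmw}
N.~Hoffman, C.~Millichap, and W.~Worden, \emph{Symmetries and hidden
symmetries of $(\epsilon,d_L)$-twisted knot complements}, Algebr. Geom.
Topol. \textbf{22} (2022), 601--656.

\bibitem{lackenby}
M.~Lackenby, \emph{The volume of hyperbolic alternating link
complements}, with an appendix by I.~Agol and D.~Thurston, Proc. London
Math. Soc. (3) \textbf{88} (2004), 204--224.

\bibitem{lmp}
N.~Lazarovich, Y.~Moriah, and T.~Pinsky, \emph{Highly twisted diagrams},
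Algebr. Geom. Topol. \textbf{25} (2025).

\bibitem{lmpp}
N.~Lazarovich, Y.~Moriah, T.~Pinsky, and J.~Purcell, \emph{Rigidity of
highly twisted plat diagrams}, preprint, 2025.

\bibitem{mt}
W.~Menasco and M.~Thistlethwaite, \emph{The classification of
alternating links}, Ann. of Math. (2) \textbf{138} (1993), 113--171.

\bibitem{meyerhoff}
R.~Meyerhoff, \emph{A lower bound for the volume of hyperbolic
3-manifolds}, Canad. J. Math. \textbf{39} (1987), 1038--1056.

\bibitem{mtr}
C.~Millichap and R.~Trapp, \emph{Flat fully augmented links are
determined by their complements}, preprint, 2023.

\bibitem{mrstz}
P.~Morgan, B.~Ransom, D.~Spyropoulos, R.~Trapp, and C.~Ziegler,
\emph{Belted sum decompositions of fully augmented links}, New York J.
Math. \textbf{31} (2025).

\bibitem{mp}
Y.~Moriah and J.~Purcell, \emph{Diagram uniqueness for highly twisted
plats}, preprint, 2016.

\bibitem{purcell}
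J.~Purcell, \emph{Cusp shapes under cone deformation}, J. Differential
Geom. \textbf{80} (2008), 453--500.

\bibitem{schubert}
H.~Schubert, \emph{Knoten mit zwei Br\"ucken}, Math. Z. \textbf{65}
(1956), 133--170.

\bibitem{waldhausen}
F.~Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently
large}, Ann. of Math. (2) \textbf{87} (1968), 56--88.

\end{thebibliography}

\end{document}
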